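\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\bA}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\sX}{\mathsf X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\nc}{\mathrm{nc}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\inn}{in}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\codim}{codim}

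\title[Resolution except for the normal-crossing locus]{Resolution Except for the Normal-Crossing Locus in Arbitrary Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a canonical resolution algorithm that preserves the normal crossings (NC) locus in every dimension and in zero, positive and mixed characteristic. It applies, for instance, over perfect fields and over $\ZZ$. It allows non-reduced NC singularities and an SNC boundary, and it commutes with regular morphisms. This extends W{\l}odarczyk's NC-preserving resolution beyond characteristic zero.

The output is a stack with finite, possibly wild and non-reduced, stabilizers. Weighted blow-ups are known to be insufficient, and we replace them by quotients of weighted blow-ups of smooth covers. The centers are built from the unipotent symmetries of weighted initial forms, without maximal contact.
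\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Resolution of singularities removes normal crossings along with everything else. Koll\'ar asked what can be achieved if the NC locus must be left intact \cite[Problem~9]{Kol08}. He observed that the pinch point already rules out an NC model among schemes, because its two branches are exchanged by monodromy. Over fields of characteristic zero, stacks remove this obstruction: NC-preserving resolution by weighted blow-ups was proved in \cite{BB26,W26,AT26,BBB26}.

Two further difficulties arise in residue characteristic $p$. First, the monodromy may be wild. Abramovich and Temkin showed that no sequence of weighted blow-ups resolves a pinch point in characteristic $2$ while preserving the NC locus, and they asked for a suitable modification of the ambient space \cite[\S\S1.4--1.5]{AT26}. Second, the weighted algorithm behind the characteristic zero proofs breaks down \cite[\S2.2]{AT26}.

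We deal with both difficulties by enlarging the class of centers. This gives NC-preserving principalization, embedded and non-embedded resolution, and compactification, with no restriction on dimension or characteristic. No earlier resolution theorem is used.

In characteristic zero our modifications are Deligne--Mumford. In general their stabilizers are finite group schemes, which cannot always be tame (Section~\ref{sec:examples}). We do not know whether they can always be made reduced, and we make no claim about resolution by schemes.

\subsection{Related Work}

Resolution preserving simple normal crossings goes back to Szab\'o \cite{Sza94} and Bierstone--Milman \cite{BM12}. Among the NC results above, that of W{\l}odarczyk \cite{W26} covers non-reduced singularities of any codimension together with a boundary. Our four theorems are modeled on his. In positive characteristic, \cite[\S1.4]{AT26} gives a non-embedded NC-preserving resolution for surfaces whose only other singularities are pinch points. Ordinary resolution in arbitrary characteristic was established in dimension three by Cossart--Piltant \cite{CP19}.

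Weighted resolution is due to McQuillan \cite{McQ20} and Abramovich--Temkin--W{\l}odarczyk \cite{ATW24}. See \cite{Tem25,W26b} for excellent $\QQ$-schemes and \cite{AQS25} for plane curves in any characteristic. We use the cobordant blow-ups of \cite{W22}, and we test centers on the weighted normal cone as in \cite{Bra25,W26b}. Our symmetry groups are weighted analogues of the ridge of Hironaka and Giraud. The count of jets in Section~\ref{sec:drop} is in the spirit of \cite{Mus02}.

\subsection{The Resolution Principle and the Center Theorem}

We follow the principle formulated in \cite{W26} and \cite[Theorem~3.1.4]{AT26}. Suppose that an invariant drops when its maximal locus is blown up. Then one can preserve any open class of singularities that is also closed in each level set. Most of this paper constructs such an invariant $\inv$ and the corresponding blow-ups. The remaining ingredient extends W{\l}odarczyk's Center Theorem.

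\begin{theorem}[Center Theorem]\label{center}
Let $x'$ be a generization of $x$ with $\inv_{x'}(\cI)=\inv_x(\cI)$. If $\cI$ is NC at $x'$, then it is NC at $x$, of the same type.
\end{theorem}

\subsection{Inseparability, weights, and stacks}

In characteristic $2$ the form $z^2+xy^2$ has weights $(\frac12,\frac13,\frac13)$. As W{\l}odarczyk noticed (see \cite[\S2.2]{AT26}), it is preserved by
\[
(z,x,y)\longmapsto(z+\eta y,\ x+\eta^2,\ y).
\]
This action moves the vertex, so removing the vertex does not improve the singularity. We adjoin $\eta$, of weight $\frac16$, as a new variable, and continue to lower its weight. The resulting center lives on a smooth cover of the ambient space. We remove the whole orbit of the vertex from its cobordant blow-up and divide by the groupoid of the cover. We call the result a \emph{twisted weighted blow-up}. The invariant counts the weights of the cover minus those of the groupoid.

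\section{Main Theorems}

Let $S$ be an excellent noetherian scheme of finite dimension, and assume that $[\kappa:\kappa^p]<\infty$ for each residue field $\kappa$ of characteristic $p>0$. Examples are the spectra of perfect or finitely generated fields, of $\ZZ$ and $\ZZ_p$, and of complete noetherian local rings with perfect residue field. A \emph{stack} is an algebraic stack of finite type over such a base, with separated quasi-finite diagonal.

Let $X$ be a regular stack, $E$ an SNC divisor, and $\cI$ a coherent ideal that is nonzero at every generic point. Fix a set of NC types (Definition~\ref{def:nc}) that is stable under generization. For example, take all types, the reduced ones, or those of prescribed codimensions. Let $X^\nc_*$ be the open set consisting of $X\smallsetminus V(\cI)$ and the NC points of these types.

\begin{theorem}[NC-preserving principalization]\label{thm:princ}
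There are an upper semicontinuous invariant $\inv(\cI)$ of $(X,E,\cI)$, with values in a well-ordered set, and a canonical sequence of twisted weighted blow-ups
\[
\Pi\colon X_n\longrightarrow\cdots\longrightarrow X_0=X
\]
with the following properties.
\begin{enumerate}
\item Each $X_i$ is regular, and each step is proper and birational with finite diagonal. The strict transform of $E$ and the exceptional divisors $D_j$ form an SNC divisor on $X_i$.
\item Each center is the maximal locus of the invariant of the controlled transform outside $(X_i)^\nc_*$. This maximum drops at each step.
\item $\Pi$ is an isomorphism over $X^\nc_*$.
\item $\cI\cO_{X_n}=\cO(-\sum m_jD_j)\cdot\cI'$, where $\cI'$ has only NC singularities of the allowed types, adapted to the final SNC divisor. In particular, if only types of codimension one are allowed, then $\cI\cO_{X_n}$ defines an NC divisor.
\item The sequence commutes with regular morphisms, up to trivial steps.
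\end{enumerate}
\end{theorem}

\begin{theorem}[Embedded NC-preserving resolution]\label{thm:emb}
Let $Y=V(\cI)$. The same procedure, applied to strict transforms, has properties \textup{(1)--(3)} and \textup{(5)}. The final strict transform of $Y$ has only NC singularities of the allowed types, adapted to the final SNC divisor.
\end{theorem}

\begin{theorem}[Non-embedded NC-preserving resolution]\label{thm:nonemb}
Let $S$ be regular, and let $Y$ be a Deligne--Mumford stack over $S$ whose NC locus $Y^\nc$ is dense, for instance a reduced scheme of finite type. There is a canonical proper birational morphism $Y'\to Y$ with finite diagonal such that $Y'$ is NC and the morphism is an isomorphism over $Y^\nc$. The preimage of $Y\smallsetminus Y^\nc$ is the support of an SNC-adapted divisor.
\end{theorem}

\begin{theorem}[NC compactification]\label{thm:comp}
Let $S$ be regular. Every separated NC scheme of finite type over $S$ is a dense open substack of an NC stack that is proper over $S$ and has finite diagonal.
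\end{theorem}

\subsection{Normal Crossing Schemes}

\begin{definition}\label{def:nc}
The ideal $\cI$ is \emph{NC adapted to $E$} at $x$ if, at a point above $x$ of some smooth $X$-scheme,
\[
\cI=(y_1,\dots,y_r,\ x_1^{a_1}\cdots x_m^{a_m}),\qquad m\ge1,\ a_i\ge1.
\]
Here the $y_i$ and $x_i$ belong to a regular system of parameters containing equations of the components of $E$ through the point, and no $y_i$ is one of these equations. The \emph{type} records $r$, the exponents, and which $x_i$ define components of $E$.

A stack is \emph{NC} if it is smooth-locally defined by an NC ideal. A divisor on it is \emph{SNC-adapted} if it is locally induced by such an $E$.
\end{definition}

For schemes this is the usual \'etale-local notion. Indeed, the stratum $V(y,x)$ is determined by multiplicity and embedding codimension, so it contains the nearby points of the fiber over $x$. One may therefore move to a separable closed point of that fiber and take an \'etale slice.

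We use the following standard results.
\begin{itemize}
\item A regular homomorphism of noetherian rings is a filtered colimit of smooth ones, and excellent henselian local rings satisfy Artin approximation \cite{Pop86}.
\item A formally smooth local homomorphism of noetherian local rings with excellent source is regular \cite{And74}.
\item Normalization commutes with regular base change. The valuative criteria may be tested on discrete valuation rings whose generic point lies in a given dense open set \cite{Sta}.
\end{itemize}

\section{The symmetry group of a weighted cone}

In this section and the next, $K$ is an algebraically closed field.

\subsection{Weighted spaces}

A \emph{weighted space} is an affine space over $K$ whose coordinates have positive rational weights. After clearing denominators it carries a contracting $\Gm$-action, and \emph{graded} means equivariant. We write $U_{\ge\sigma}$ for the subspace of $U$ on which the coordinates of weight $<\sigma$ vanish, and define $U_{>\sigma}$ similarly. We use three elementary facts.
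\begin{itemize}
\item A smooth graded closed subvariety is a weighted space.
\item A graded map whose differential at $0$ is injective, bijective or surjective is respectively a closed immersion, an isomorphism, or a projection in suitable graded coordinates (a \emph{submersion}).
\item Dimension is upper semicontinuous in a family of graded closed subschemes.
\end{itemize}

A polynomial map $\gamma\colon U\to H$ of weighted spaces has \emph{depth $\ge\sigma$} if every monomial of its $j$-th component has weight at most $\wt(h_j)-\sigma$. Composition with a graded map preserves this condition. The maps of positive depth form a weighted space $\Gamma(U,H)$, graded by depth. Let $\Gamma_0(U,H)$ consist of those with $\gamma(0)=0$. The set $\mathrm{id}+\Gamma(U,U)$ is a graded unipotent group. Its elements of depth $\ge\sigma$ form a normal subgroup.

\begin{definition}
A \emph{cone} $(U,F,H,t)$ consists of weighted spaces $U$ and $H$, a set $F$ of forms of weight $1$ on $U$, and a graded map $t\colon U\times H\to U$. We require that $t(u,0)=u$ and that $f(t(u,h))=f(u)$ for $f\in F$.
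\end{definition}

Let $G(U)$ be the \emph{reduced} subgroup of $\mathrm{id}+\Gamma(U,U)$ fixing every $f\in F$, and let $G_0(U)\subset G(U)$ be the reduced stabilizer of the origin. Both are weighted spaces. There is a graded map
\[
\fa\colon\Gamma(U,H)\longrightarrow G(U),\qquad \fa(\gamma)(u)=t(u,\gamma(u)).
\]
A cone restricts to a cone on $U_{\ge\sigma}$, with $H$ replaced by $H_{\ge\sigma}$.

\begin{definition}
A cone is \emph{finite} if $t(0,h)=0$ only for $h=0$. It is \emph{stable at level $\sigma$} if
\[
\fa\colon\Gamma(U_{\ge\sigma},H_{\ge\sigma})_{\ge\sigma}\longrightarrow G(U_{\ge\sigma})_{\ge\sigma}
\]
is an isomorphism. It is \emph{stable} if it is finite and stable at every level $\sigma>0$.
\end{definition}

Stability is open in families. Indeed, only finitely many levels matter, finiteness and injectivity of $d\fa$ are open conditions, and the dimension of the target is upper semicontinuous.

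\subsection{Adding variables of lower weight}

Call a cone \emph{prepared above $\rho$} if
\begin{itemize}
\item all weights of $U$ and $H$ exceed $\rho$, and it is stable at every level $\sigma>\rho$;
\item $\fa\colon\Gamma(U,H)\to G(U)$ is a closed immersion, and $G_0(U)=\fa(\Gamma_0(U,H))$.
\end{itemize}
Such a cone is finite, as one sees by applying $\fa$ to constant maps.

For the rest of this section, consider a cone $(U\times V,F,H,t)$ in which $V$ has pure weight $\rho$ and whose restriction to $U$, with the same $H$, is prepared above $\rho$. Then $t$ fixes the coordinates $v$ of $V$, and $G(U\times V)$ acts on them by translations.

\begin{lemma}\label{propagate}
For the cone on $U\times V$, the map $\fa$ is a closed immersion and $G_0=\fa(\Gamma_0)$. If $G(U)_{\ge\sigma}$ lies in the image of $\fa$, then so does every element of $G(U\times V)_{\ge\sigma}$ that fixes $v$. In particular, $G(U\times V)_{>\rho}$ lies in the image of $\fa$.
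\end{lemma}

\begin{proof}
The substitution $v\mapsto\lambda v$ gives a family of cones. For $\lambda\ne0$ they are isomorphic to the given one, and for $\lambda=0$ the variables $v$ do not occur. It suffices to treat $\lambda=0$. Indeed, injectivity of $d\fa$ is open, and the other assertions then amount to upper bounds for the dimensions of irreducible groups.

Let $\lambda=0$. Injectivity of $d\fa$ follows by expanding in $v$. An element of $G(U\times V)$ fixing $v$ is a polynomial map $g\colon V\to G(U)$ of positive depth. If its depth is $\ge\sigma$, it has values in $G(U)_{\ge\sigma}$, so under the stated hypothesis it comes from $\Gamma(U\times V,H)_{\ge\sigma}$.

An element of $G_0$ fixes $v$ and has the form $g(0)g'$, where $g(0)\in G_0(U)$ and $g'(0)=1$. Every nonconstant term of $g'$ contains $v$, so $g'$ has values in $G(U)_{>\rho}\cong\Gamma(U,H)_{>\rho}$. Hence
\[
\dim G_0(U\times V)=\dim\Gamma_0(U,H)+\dim\{\gamma:\gamma|_{v=0}=0\}=\dim\Gamma_0(U\times V,H).\qedhere
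\]
\end{proof}

Call $V$ \emph{essential} if the map $\Lie G(U\times V)\to V$ is zero. In characteristic $p$ the subspace $V_{\rm tr}\subset V$ of translations induced by $G(U\times V)$ may still be nonzero. Choose a complement $V_c$ to it, and put
\[
\Xi=\Lie G(U\times V)/\operatorname{im}d\fa,\qquad e(U)=\codim_U\big(G(U)\cdot0\big).
\]

\begin{lemma}\label{bounds}
Let $V$ be essential, and let $N$ be a common denominator of the weights of $U$ and $H$.
\begin{enumerate}
\item $e(U\times V)\ge e(U)+\dim V_c$.
\item $\Xi$ is a graded subquotient of $\Gamma(U\times V_c,U)$, and there is a surjective graded polynomial map $\Xi\to V_{\rm tr}$.
\item $\dim V$ and $\dim\Xi$ are bounded in terms of $\rho$, the weights of $U$, and $e(U\times V)$.
\item If $\rho\notin N^{-1}\ZZ$, then $\Xi$ has no part of weight $\rho$. If moreover $V\ne0$, then $e(U\times V)>e(U)$.
\end{enumerate}
\end{lemma}

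\begin{proof}
(1) The orbit of the origin maps onto $V_{\rm tr}$ with isomorphic fibers. The fiber over $0$ lies in $G(U)\cdot0$.

(2) Put $G=G(U\times V)$, $L=\Lie G$ and $A=U\times V_c$. Write $A_x=A\times\{x\}$ for $x\in V_{\rm tr}$. The elements of $L$ are vector fields with no $V$-component, so restriction to $A_0$ gives a map $L\to\Gamma(A,U)$. We show that any $\xi$ in its kernel lies in $\operatorname{im}d\fa$.

Every monomial of $\xi$ contains a coordinate of $V_{\rm tr}$, so $\xi|_{A_x}$ has depth $>\rho$. Choose $g\in G$ carrying $A_x$ to $A_0$. Then $(g_*\xi)|_{A_0}$ has depth $>\rho$, so it is the restriction of the component $\zeta\in L_{>\rho}$ of $g_*\xi$. Thus $\xi$ agrees on $A_x$ with $g_*^{-1}\zeta\in L_{>\rho}$, which lies in $\operatorname{im}d\fa$ by Lemma~\ref{propagate}. Consequently $\xi|_{A_x}$ lies in the image of
\[
M(x)\colon\Gamma(A,H)\to\Gamma(A,U),\qquad\gamma\mapsto\sum_j\gamma_j\,\frac{\partial t}{\partial h_j}\Big|_{h=0,\,A_x}.
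\]
The map $M(0)$ is injective by Lemma~\ref{propagate}, and by homogeneity so is every $M(x)$. Hence $\xi=M(x)\gamma(x)$ with $\gamma$ polynomial in $x$. Taking the homogeneous components of positive depth gives $\xi\in\operatorname{im}d\fa$.

Next choose a graded map $\varsigma\colon\Xi\to G$ whose differential splits $L\to\Xi$. Then $(\xi,\gamma)\mapsto\varsigma(\xi)\fa(\gamma)$ is an isomorphism onto $G$. As $\fa(\gamma)$ fixes $v$, the induced map $\Xi\to V_{\rm tr}$ is onto.

(3) This follows from (1) and (2).

(4) Here $G(U)_{\ge\rho}=G(U)_{>\rho}$. The graded map $G_{\ge\rho}\to V$ is linear, hence zero. Lemma~\ref{propagate} now gives the first assertion. If $V_c=0$, the weights of $\Xi$ lie in $N^{-1}\ZZ$ by (2). Every graded map $\Xi\to V$ is then zero, so $V=0$. If $V_c\neq0$, apply (1).
\end{proof}

\section{Canonical Centers and Initial Forms}

\subsection{Weighted germs}

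A \emph{germ} is the spectrum of a complete regular local ring with residue field $K$. It may have mixed characteristic. Morphisms of germs are local, products are completed, and \emph{smooth} means obtained by adjoining power series variables. For a weighted space $H$, we write $P\times H$ for the germ obtained from $P$ by adjoining the coordinates $h$.

A \emph{weighted germ} $P$ has a regular system of parameters $u_i$ with rational weights $w_i\ge0$. Let $\cJ_w$ be the ideal generated by the monomials of weight $\ge w$, and let $P_+$ be the weighted space of the coordinates of positive weight. For $f\in\cJ_w$, the \emph{initial form} $\inn_w f\in K[P_+]$ is its class modulo $\fm\cJ_w+\cJ_{>w}$. A morphism $\theta\colon Q\to P$ is \emph{filtered} if $\theta^*u_i\in\cJ_{w_i}$ for all $i$. It then induces a graded map $\bar\theta\colon Q_+\to P_+$.

Any regular system of parameters $u_i'\in\cJ_{w_i}$ defines the same filtration. In particular, graded automorphisms of $P_+$ can be realized by changes of coordinates. The filtration determines the weights, through the filtration it induces on $\fm/\fm^2$.

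An \emph{arc} $a$ of $P$ is a local homomorphism from $\cO_P$ to a discrete valuation ring. Put
\[
|a|=\min_{w_i>0}\ \ord a(u_i)/w_i .
\]
Monomial valuations show that $f\in\cJ_w$ if and only if $\ord a(f)\ge w|a|$ for all arcs.

\begin{remark}[Lowering a weight]\label{lower}
Let the coordinates be $(q,v)$, where $q$ has positive weights in $N^{-1}\ZZ$ and $v$ has weight $\sigma>0$. The set
\[
\Lambda_N=\{i/(Nj):1\le i\le N,\ j\ge1\}
\]
accumulates only at $0$. Let $w\in N^{-1}\ZZ\cap(0,1]$ and $f\in\cJ_w$. If $\inn_wf$ does not involve $v$, then $f$ stays in $\cJ_w$ when $\sigma$ is lowered to the next element of $\Lambda_N$. Note also that a monomial of weight $w$ that involves $v$ has degree at least $1/(N\sigma)$ in $v$. This gives convergence in the constructions below.
\end{remark}

\subsection{Centers and the invariant}

Let $\sX$ be a germ with an ideal $\cI\subset\fm$.

\begin{definition}
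A \emph{chart} consists of a weighted germ $P$ smooth over $\sX$, with $\cI\cO_P\subset\cJ_1$, and an identification $P\times_\sX P=P\times H$ over the first factor. We require that the diagonal is $h=0$, that the second projection $t\colon P\times H\to P$ is filtered, and that all weights are at most $1$.

Its cone is $(P_+,\inn_1\cI,H,\bar t)$. The chart is a \emph{center} if this cone is finite, and a \emph{stable center} if it is stable. Its \emph{invariant} is the function
\[
\chi(w)=\#\{i:w_i=w\}-\#\{j:\wt h_j=w\},\qquad 0<w\le1 .
\]
We write $\chi\succ\chi'$ if $\chi(w)<\chi'(w)$ at the largest $w$ where they differ.
\end{definition}

For $H=0$ these are the admissible centers $(u_i^{1/w_i})$ of \cite{ATW24}, with their lexicographic order.

\begin{lemma}\label{arcs}
For a center, every arc $(a,h)$ of $P\times H$ satisfies $|h|\ge\min(|a|,|t(a,h)|)$. Hence a morphism to $P\times H$ is filtered if and only if both of its projections to $P$ are filtered.
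\end{lemma}

\begin{proof}
Otherwise the leading coefficients of $h$ at scale $|h|$ give a nonzero solution of $\bar t(0,h)=0$ over an extension of $K$.
\end{proof}

\subsection{Construction of a stable center}\label{sec:run}

A \emph{state of level $\rho$} is a chart with $P_+=U\times V$ and no coordinates of weight zero, where $V$ has weight $\rho$ and the cone on $U$ is prepared above $\rho$. We start at level $1$ with $P=\sX$ and $U=H=0$. One step consists of four operations.

\smallskip
\emph{(a) Removing superfluous variables.} Let $V_2$ be the image of $\Lie G(U\times V)\to V$. Choose a complement $V_1$, and put $U'=U\times V_1$. Choose a graded map $g\colon V_2\to G(U\times V)$ such that $g_{v_2}$ translates $V$ by $v_2$. Change coordinates by the graded automorphism $(u',v_2)\mapsto g_{v_2}(u',0)$, which fixes $U'$ and the coordinates $v$. Now $F$ does not involve $v_2$, and $V_1$ is essential.

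\smallskip
\emph{(b) Adjoining new variables.} Let $\Theta$ be the weight $\rho$ part of $\Xi$ for the cone on $U'$. Lift it to a graded map $g\colon\Theta\to G(U')$. Adjoin the coordinates $\eta$ of $\Theta$ to $P$. Then $H$ becomes $H'=H\times\Theta$, the new coordinates $\delta$ being the differences of the two copies of $\eta$. Replace $u'$ by lifts of $g_\eta^{-1}(u')$, which does not change $F$, and put $V'=V_2\times\Theta$.

For $v'=0$, the $U'$-component of the new $\bar t$ is
\[
t^\circ(u',h,\delta)=g_\delta^{-1}\,\bar t(u',h).
\]
We have $\Gamma(U',H')=\Gamma(U',H)\times\Theta$, and the map associated with $t^\circ$ is $\fa^\circ(\gamma,\delta)=g_\delta^{-1}\fa(\gamma)$. By Lemma~\ref{propagate} and the choice of $\Theta$, it is a closed immersion that maps $\Gamma_0$ onto $G_0$ and is an isomorphism in depth $\ge\rho$. At levels above $\rho$ nothing has changed.

\smallskip
\emph{(c) Normalizing $h'$.} For fixed $(v',h')$, the $U'$-component of $\bar t(\cdot,v',h')$ belongs to $G(U')_{\ge\rho}$. It therefore equals $\fa^\circ(\gamma_{v',h'})$, with $\gamma$ depending polynomially on $(v',h')$. The graded map $\tilde h=\gamma_{v',h'}(u')$ vanishes for $h'=0$ and equals $h'$ for $v'=0$. Take lifts of $\tilde h$ vanishing on the diagonal as new coordinates. The $U'$-component of $\bar t$ becomes $t^\circ(u',\tilde h)$, which does not involve $v'$.

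\smallskip
\emph{(d) Lowering the level.} Let $N$ be the least common denominator of the weights of $U'$ and $H'$. Lower the weight of $V'$ to the next element $\rho'$ of $\Lambda_N$. By Remark~\ref{lower} we still have a chart. It is a state of level $\rho'$, because the interval $(\rho',\rho)$ contains no element of $N^{-1}\ZZ$.

\smallskip
Call the step \emph{active} if $V_1\times\Theta\ne0$.

\begin{proposition}\label{exist}
Only finitely many steps are active, and the states converge to a stable center, in which the remaining variables $v$ have weight zero. Its weights lie in $N^{-1}\ZZ$, where $N$ is the least common denominator of the support of $\chi$.
\end{proposition}

\begin{proof}
The orbit of the origin contains the finite image $\bar t(0,H)$. Thus
\[
e(U)\le\dim U-\dim H\le\dim\sX .
\]
By Lemma~\ref{bounds}, $e$ never decreases, and it increases whenever $N$ does. Hence $N$ is eventually constant. All active levels lie in the finite set $N^{-1}\ZZ\cap(0,1]$, and the levels tend to $0$.

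An inactive step changes the coordinates only by terms involving $v$, and it does not change the cone on $U$. By Remark~\ref{lower} the coordinates converge. The limit is a chart whose cone is finite and stable at every level.

Finally, $\chi(\rho)=\dim V_1-\dim\Theta$ at a step of level $\rho$. By Lemma~\ref{bounds}(4),
\begin{equation}\label{newden}
\text{an active step that enlarges $N$ has $\Theta=0$ and $\chi(\rho)>0$.}
\end{equation}
This proves the last assertion.
\end{proof}

In residue characteristic zero $\Theta$ is always zero, since a vector field of $G$ that vanishes at the origin is then tangent to $G_0$. So $H=0$, and we obtain an ordinary weighted center.

\begin{proposition}\label{wellorder}
For each $c$, the invariants produced by this construction that satisfy $\sum_w\chi(w)\le c$ form a well-ordered set.
\end{proposition}

\begin{proof}
Record a run of the construction by its sequence of pairs $(\dim V_1,\dim\Theta)$. This sequence determines the levels and $\chi$. Since $e\le c$ throughout, Lemma~\ref{bounds}(3) leaves finitely many possibilities for each pair, given the preceding ones.

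Suppose that $\chi_1\succ\chi_2\succ\cdots$. After passing to a subsequence, the records converge term by term. In the limit record $N$ increases at most $c$ times, so that record has finitely many active steps and a final denominator $N$. For large $j$, the $j$-th record first differs from the limit at an active step of level $\rho_j<1/N$, and $\rho_j\to0$. By \eqref{newden}, $\chi_j(\rho_j)>0$. For $k\gg j$, the functions $\chi_k$ and $\chi_j$ agree above $\rho_j$ and $\chi_k(\rho_j)=0$. Thus $\chi_k\succ\chi_j$, a contradiction.
\end{proof}

\subsection{Lifting and uniqueness}

Let $P$ be a stable center. Let $Q$ be a weighted germ over $\sX$ with coordinates $(q,v)$, where $q$ has weights $\ge\rho>0$ and $v$ has weight $\sigma>0$. Let $\theta\colon Q\to P$ be a filtered $\sX$-morphism such that $\bar\theta(q,0)$ is a submersion onto $P_{\ge\rho}:=(P_+)_{\ge\rho}$.

\begin{lemma}\label{onestep}
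Suppose that $\sigma\ge\rho$ and that the forms $F\circ\bar\theta$ do not involve $v$. Then there are functions $h_j\in\cJ_{\wt h_j}\cap(v)$ such that $t(\theta,h)$ has graded map $\bar\theta(q,0)$. If $v=(l,l')$ and $\bar\theta(q,l,0)=\bar\theta(q,0,0)$, we may take $h_j\in(l')$.
\end{lemma}

\begin{proof}
The map $\bar\theta$ has values in $P_{\ge\rho}$. Choose graded coordinates $q=(u,b)$ with $\bar\theta(u,b,0)=u$. Then $g_{b,v}=\bar\theta(\cdot,b,v)$ is a family of automorphisms of depth $\ge\rho$ that preserve $F$. The parameter space is reduced, so this family is a morphism to $G(P_{\ge\rho})_{\ge\rho}$.

By stability, $g_{b,v}^{-1}=\fa(\gamma_{b,v})$ for a unique graded family $\gamma$, and $\gamma$ vanishes wherever $g=1$. Lift $h=\gamma_{b,v}(\bar\theta(u,b,v))$ monomial by monomial.
\end{proof}

\begin{lemma}\label{lifting}
Let $0\le\rho'<\min(\rho,\sigma)$, and suppose that $P$ has no weight in $(\rho',\rho)$. Suppose that $\cI\cO_Q\subset\cJ_1$ when $v$ is given weight $\rho'$. Then there is an $\sX$-morphism $\theta_1\equiv\theta\bmod(v)$ that is filtered for this weight. If $H$ has no weight in $(\rho',\sigma]$, then $\theta_1$ and $\theta$ have the same linear part.
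\end{lemma}

\begin{proof}
As long as $\sigma>\rho'$, the forms $F\circ\bar\theta$ cannot involve $v$. Apply Lemma~\ref{onestep} with $\min(\rho,\sigma)$ in place of $\rho$, lower $\sigma$ by Remark~\ref{lower}, and repeat. The process ends if $\rho'>0$ and converges if $\rho'=0$. A correction has a linear term only when $\sigma$ is a weight of $H$.
\end{proof}

\begin{theorem}\label{unique}
Two stable centers $P,P'$ of $\cI$ have the same invariant. Moreover, $P\times_\sX P'\cong P\times H'$ over $P$, in such a way that every arc satisfies $|(a,a')|=\min(|a|,|a'|)$.
\end{theorem}

\begin{proof}
For $\sigma\ge0$, a \emph{$\sigma$-correspondence} is a weighted germ $Q$ with coordinates $q$ of weights $>\sigma$ and $v$ of weight $\sigma$, together with filtered $\sX$-morphisms $\theta\colon Q\to P$ and $\theta'\colon Q\to P'$. We require that $\bar\theta(q,0)$ is a submersion onto $P_{>\sigma}$, that the linear part of $\theta$ maps the $v$-space onto the space of the remaining coordinates, and the same for $\theta'$. The product $P\times_\sX P'$ is a $1$-correspondence.

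Suppose we have a $\sigma$-correspondence with $\sigma>0$. Let $\sigma^-$ be the next smaller weight of $P,P',H,H'$, or $0$ if there is none. Let $L$ be the space of the coordinates of $P$ of weight $<\sigma$, regarded as having weight $\sigma$. Together, $\bar\theta$ and the linear part of $\theta$ in $v$ give a submersion $Q_+\to P_{\ge\sigma}\times L$. So there is a graded family of automorphisms $\beta_l$ of $Q_+$, for $l\in L$, that preserve $\bar\theta$ and translate $L$ by $l$, with $\beta_0=1$. Define $\beta'_{l'}$ likewise for $P'$. Both families preserve $\inn_1(\cI\cO_Q)$.

Adjoin $l,l'$ to $Q$, and use coordinates $(q^+,l,l')$ with $(q,v)=\beta_l\beta'_{l'}(q^+)$ on the graded level. Lemma~\ref{onestep} corrects $\theta$ by elements of $(l')$ and $\theta'$ by elements of $(l)$, so that both graded maps depend only on $q^+$. The $l$-space still maps onto $L$, and the $l'$-space onto $L'$.

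Now take the functions $\theta^*u_i$ with $w_i\ge\sigma$ as part of $q^+$. This does not change the tangent space of $q^+=0$. Then $\theta$ remains filtered when $(l,l')$ is given weight $\sigma^-$, so $\cI\cO_Q\subset\cJ_1$ for that weight. After lowering $\sigma$ slightly, Lemma~\ref{lifting} makes $\theta'$ filtered for the weight $\sigma^-$ without changing its linear part. This is a $\sigma^-$-correspondence.

After finitely many steps we have a $0$-correspondence. There the coordinates of $P$ form part of a weighted coordinate system of $Q$, so $\theta$ has a filtered section. We obtain a filtered $\sX$-morphism $\psi\colon P\to P'$. The isomorphism $(a,h')\mapsto(a,t'(\psi(a),h'))$ has the stated property by Lemma~\ref{arcs}. That property determines the filtration and is symmetric in $P$ and $P'$. Hence $P\times H'$ and $P'\times H$ have the same weights, and $\chi=\chi'$.
\end{proof}

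\subsection{The logarithmic setup}\label{sec:log}

Let $E=V(e_1\cdots e_k)$ be an SNC divisor on $\sX=\Spec\cO$. Its \emph{nodal cover} is the germ
\[
\widetilde\sX=\Spec\cO[[\tau_i,\tau_i']]/(\tau_i\tau_i'-e_i).
\]
The torus $T=(K^*)^k$ acts on it through multiplicative representatives, with opposite characters on $\tau_i$ and $\tau_i'$. The ring of invariants is $\cO$.

An \emph{adapted center} is a weighted germ $P$ smooth over $\sX$, whose coordinates include the $e_i$, together with weighted coordinates $h$ on $P\times_\sX P$. We require that its base change to $\widetilde\sX$ is a stable center, when $e_i$ is replaced by $\tau_i,\tau_i'$, each of half its weight. Its invariant is that of this base change.

\begin{proposition}\label{adapted}
Adapted centers exist, and Theorem~\ref{unique} holds for them.
\end{proposition}

\begin{proof}
We run the construction on $\widetilde\sX$ so that every state is such a base change. We also show inductively that $T$ fixes the orbit $G(U)\cdot0$ pointwise.

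The cone of such a state carries the action of $T$ and of the involutions $\tau_i\leftrightarrow\tau_i'$. So each of $V_2$ and $V_{\rm tr}$ is a sum of planes $\langle\tau_i,\tau_i'\rangle$ and a subspace fixed by $T$. Choose all complements and lifts $T$-equivariantly. A function with the character of $\tau_i$ is divisible by $\tau_i$. Therefore the equivariant coordinate changes of the construction fix $\tau_i,\tau_i'$, and they alter the other coordinates by invariant polynomials. These changes descend, and it remains to show that $T$ acts trivially on $\Theta$.

If $V_{\rm tr}$ contained the $i$-th plane, the $i$-th factor of $T$ would act trivially on $\Gamma(U\times V_c,U)$, hence on $\Xi$. This contradicts the equivariant surjection $\Xi\to V_{\rm tr}$ of Lemma~\ref{bounds}. So $T$ fixes $V_{\rm tr}$.

Let $O\subset G(U)\cdot0$ be the fiber of $G(U')\cdot0$ over $0\in V_{\rm tr}$. Take $g\in G(U')$ and $\zeta\in T$ of finite order $n$, and put $\kappa=g^{-1}\zeta g\zeta^{-1}$. Then $\kappa$ preserves $O$, and $\zeta(go)=g\kappa o$ for $o\in O$. So $\kappa^n$ acts trivially on $O$. Since $\kappa$ is unipotent and $n$ is invertible in $K$, so does $\kappa$. Thus $\zeta$ fixes $G(U')\cdot0$, and $\kappa\in G_0(U')$. Differentiating in $g$ and using Lemma~\ref{propagate} shows that $\zeta$ acts trivially on $\Xi$. Such $\zeta$ are dense in $T$, which proves existence.

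For two adapted centers, apply Theorem~\ref{unique} on $\widetilde\sX$. The filtration on the product is $T$-stable, by its description through arcs. The $T$-invariant components of the coordinates $h'$ lie in the same ideals $\cJ_w$ and have the same relative differentials at the origin. They are the required coordinates on $P\times_\sX P'$. To check the equality for arcs, lift them through $\tau_i=\tau_i'=\sqrt{e_i}$.
\end{proof}

\section{Resolution by twisted weighted blow-ups}

\subsection{Presentations}

We return to $(X,E,\cI)$. A \emph{geometric germ} at $x\in X$ is a regular morphism $\sX\to X$ from a germ, sending the closed point to $x$.

Geometric germs exist, with arbitrarily large $K$. Let $A$ be a local ring of an atlas. If its residue field is imperfect, let $a_i\in A$ lift a finite $p$-basis of it. The completion of $A[\xi_i^{1/p^\infty}]$ at $(\fm_A,\xi_i-a_i)$ is a regular local ring with perfect residue field. It is flat over $A$ with geometrically regular closed fiber, hence formally smooth and therefore regular over $A$. Finally, extend the perfect residue field to $K$.

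For $x\in V(\cI)$, define $\inv_x(\cI)$ as the invariant of an adapted center on a geometric germ at $x$. Elsewhere put $\inv_x(\cI)=-\infty$. Independence of the germ is shown below.

\begin{definition}
A \emph{presentation} consists of the following data.
\begin{itemize}
\item Smooth morphisms $P\to X_0\to X$ from affine schemes, with composite $\varphi$, and equations $e_i$ of the components of $E$ on $X_0$.
\item Functions $u_i$ on $P$ of positive weights $w_i$. Along $W=V(u)$ they belong to regular systems of parameters containing the $e_i$ that vanish at the point.
\item Weighted functions $h$ on an \'etale neighborhood of the diagonal of $P\times_{X_0}P$ that form relative coordinates along the diagonal.
\end{itemize}
We require that $\cI\cO_P\subset\cJ_1$ and that the second projection is filtered for $(u,h)$. We also require that the cones at all geometric points of $W$ are stable after the substitution $e_i=\tau_i\tau_i'$. Their weights must lie in $N^{-1}\ZZ\cap(0,1]$, where $N$ is the least common denominator of the support of their invariant $\chi$.
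\end{definition}

Presentations pull back under regular morphisms. Over a geometric germ of $X_0$, their completions at $K$-points of $W$ are adapted centers.

\begin{lemma}\label{algebraize}
Let $\sX$ be a geometric germ at $x\in V(\cI)$. There is a presentation with $x\in\varphi(W)$ that has the weights of the adapted center constructed on $\sX$.
\end{lemma}

\begin{proof}
That center is the completion of an affine space over $\sX$. The condition $\cI\cO_P\subset\cJ_1$ is a finite system of polynomial equations in the $u_i$ and auxiliary unknowns. By Artin approximation we may replace the $u_i$, to high order, by elements of the henselization, keeping the $e_i$.

Give the coordinates of weight zero a small positive weight. For a close enough approximation, the filtration and the cone are unchanged, so we have a state. Continue the construction from it. Operations (a) and (b) are trivial, so only $h$ changes, and the limit is an adapted center with the new $u$. The conditions that $t$ is filtered and that $h$ vanishes on the diagonal are now polynomial equations in $h$. So we may approximate $h$ as well.

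By Popescu's theorem these data descend to a smooth $X$-scheme $X_0$. The parameter condition and stability hold at the image of the closed point, and both are open conditions.
\end{proof}

Let $P,P'$ be two presentations, and let $z\in W\times_XW'$. Pull both back to $X_0\times_XX_0'$, and then to a geometric germ over which $z$ becomes rational. Proposition~\ref{adapted} gives $\chi=\chi'$. It also gives, on a geometric germ of $P\times_XP'$ at $z$,
\begin{equation}\label{product}
\text{relative coordinates $h'$ over $P$ with }\ |(u,h')|=\min(|u|,|u'|)\ \text{ on all arcs.}
\end{equation}
Together with Lemma~\ref{algebraize}, this shows that $\inv$ is well defined, that it commutes with regular morphisms, and that it equals $\chi$ on $\varphi(W)$.

Let $\dim X$ be the largest codimension of a point of $X$. It does not increase under birational morphisms of stacks. This follows from the dimension inequality on quasi-finite flat covers by schemes.

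\begin{lemma}\label{dimbound}
We have $\sum_w\chi(w)\le2\dim X$. Hence the invariants on stacks of bounded dimension form a well-ordered set.
\end{lemma}

\begin{proof}
By \eqref{product}, the fibers of $W\to X$ have codimension $\#h$ in those of $P\to X$. So the image of a generic point of $W$ has codimension $\#u-\#h$. The sum $\sum\chi(w)$ exceeds this by the number of $e_i$ among the $u_i$, which is at most $\dim X$. Now apply Proposition~\ref{wellorder}.
\end{proof}

\subsection{The cobordant blow-up and its groupoid}

The \emph{cobordant blow-up} of a presentation is
\[
B=\Spec\cO_P[s,u']/(u_i-s^{Nw_i}u_i').
\]
It is regular and has the usual $\Gm$-action. The divisor $V(s)=W\times P_+$ and the strict transform of $E$ form an SNC divisor. We use this divisor for invariants on $B$. The \emph{controlled transform} is $\cI^c=s^{-N}\cI\cO_B$, and the \emph{vertex} is $V(u')$. Let $\Omega\subset V(s)$ be the union of the sets $\bar t(0,H)$ over the points of $W$. It is closed, because the cones are finite.

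\begin{lemma}\label{groupoid}
Let $P,P'$ be presentations with the same invariant. Let $R$ be the normalization of the closure of $\{s\ne0\}$ in $B\times_{X\times\bA^1}B'$. Then $R$ is smooth over $B$ and over $B'$.
\end{lemma}

\begin{proof}
Away from $W\times_XW'$ the function $s$ is invertible, and the claim is clear. At a point of $W\times_XW'$, pass to the germ in \eqref{product}. Its cobordant blow-up for $(u,h')$ is normal and maps to both $B$ and $B'$. It is finite over their product, by \eqref{product} and the valuative criterion for integral dependence. So it is the base change of $R$. It is regular over $B$, with relative coordinates $s^{-N\wt h'}h'$. Hence $R\to B$ is smooth, and symmetrically for $B'$.
\end{proof}

Fiber products of these spaces over $B$ are normal, so the groupoid operations extend uniquely from $s\ne0$. Thus $R\rightrightarrows B$ is a smooth $\Gm$-equivariant groupoid, finite over $B\times_{X\times\bA^1}B$. It preserves $s$, $\cI^c$ and the boundary. Each point of $\Omega$ is joined to the vertex by an arrow.

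\subsection{The invariant drops}\label{sec:drop}

We first describe the center at the vertex. Take a stable center on a germ, with cone $(U,F,H,\bar t)$. Let $\mathsf B$ and $\mathsf R=\mathsf B\times H$ be the completions at the origin of the cobordant blow-ups of $P$ and $P\times H$. By Lemma~\ref{arcs}, $\mathsf R$ is a groupoid on $\mathsf B$. On $\mathsf R$, give $u_i'$ the weight $w_i$ and all other coordinates the weight zero.

Two arrows with the same target differ by an arrow. So the fiber square of the target map $\mathsf R\to\mathsf B$ is $\mathsf R\times H$. Its second projection acts on $u'$ by the rescaled map $t$, whose initial form is $\bar t$. Hence \emph{the target map is a stable center of $\cI^c$, with the original cone}. The same holds after the base change $s=\tau\tau'$. It also holds after restriction to the fiber $\widehat U\subset\mathsf B$, where it gives a stable center
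\begin{equation}\label{conecenter}
\bar t\colon\widehat U\times H\longrightarrow\widehat U
\end{equation}
of the ideal $(F)$ at the origin.

\begin{lemma}\label{jets}
Let $b\in U(K)\smallsetminus\bar t(0,H)$. Consider a germ that contains $\widehat U_b$ as a closed subscheme, and an ideal on it whose restriction contains $F$. Every center $P'$ of this ideal has invariant $\chi'\prec\chi$.
\end{lemma}

\begin{proof}
Suppose that $\chi'\succeq\chi$. Let $1=\rho_0>\dots>\rho_n>0$ include all positive weights occurring in the two centers. Let $Q_j$ be the weighted germ over $K$ with $\dim U+1$ variables of each weight $\rho_0,\dots,\rho_j$.

A \emph{$j$-jet} is a morphism $\Spec(\cO_{Q_j}/\cJ_2)\to U$. It is \emph{admissible} if it pulls $F$ back into $\cJ_1$. The $j$-jets at a given point form an affine space $M_j$. Let $\nu_j(w)$ be the number of nonconstant monomials on $Q_j$ of weight $<w$. By smoothness, a lift of a jet to a center extends to $Q_j$. Whether the extension is filtered depends only on its truncation.

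Let $Z_j$ be the closure of the set of jets at $0$ that have a filtered lift to \eqref{conecenter}. Define $Z_j'$ in the same way at $b$, using $P'$. On the smooth variety of all lifts, being filtered imposes $\sum\nu_j(w_i)$ equations. By Lemma~\ref{arcs}, the filtered lifts of one jet, if there are any, have codimension $\sum\nu_j(\wt h_i)$ among all its lifts. For \eqref{conecenter} the equations are linear and independent. Therefore $Z_j$ is irreducible, and
\begin{equation}\label{count}
\codim Z_j=\sum_w\chi(w)\nu_j(w),\qquad\codim Z'\le\sum_w\chi'(w)\nu_j(w)
\end{equation}
for every component $Z'$ of $Z_j'$.

Let $\mathcal Z_j\subset\bA^1\times M_j$ be the closure of the family $\lambda\cdot Z_j'$ of jets at $\lambda\cdot b$, for $\lambda\ne0$. Its fiber $Z_j''$ at $\lambda=0$ consists of admissible jets at the origin. The components of $Z_j''$ obey the bound in \eqref{count}. Constant extension from $Q_j$ to $Q_{j+1}$ maps $Z_j''$ into $Z''_{j+1}$.

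We prove the following statements by induction on $j\le n$.
\begin{enumerate}
\item[(i)] Some dense open $Z_j^\circ\subset Z_j$ is open among all admissible jets and consists of jets with a filtered lift that is a submersion onto $U_{\ge\rho_j}$.
\item[(ii)] $Z_j\subset Z_j''$, and $\chi'(\rho_i)=\chi(\rho_i)$ for $i<j$.
\end{enumerate}
For $j=0$ every lift is filtered, and both are clear. For the inductive step, consider the admissible $(j+1)$-jets that restrict into $Z_j^\circ$. They form a nonempty open set of admissible jets, which lies in $Z_{j+1}$ by Lemma~\ref{lifting}. Since a general filtered lift is a submersion, (i) follows.

By constant extension, this open set meets $Z_{j+1}''$. So a component of $Z_{j+1}''$ lies in $Z_{j+1}$. We have $\nu_{j+1}(\rho_j)>0$, and $\nu_{j+1}(w)=0$ for $w\le\rho_{j+1}$. Thus \eqref{count} gives $\chi'(\rho_j)\ge\chi(\rho_j)$. As $\chi'\succeq\chi$, equality holds, and the component is all of $Z_{j+1}$. This proves (ii).

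Finally, choose a formal curve in $\mathcal Z_n$ through a point of $Z_n^\circ$, along which $\lambda=\lambda(\epsilon)$ is not identically zero. It gives a morphism $Q_n\times\Spec K[[\epsilon]]\to\widehat U$ that pulls $F$ back into $\cJ_1$, where $\epsilon$ has weight zero. By Lemma~\ref{lifting}, it has a filtered lift to \eqref{conecenter}. At the origin of $Q_n$ this reads $\lambda(\epsilon)\cdot b=\bar t(0,h(\epsilon))$. Since $\bar t(0,H)$ is closed and graded, it contains $b$, a contradiction.
\end{proof}

\begin{proposition}\label{drop}
We have $\inv(\cI^c)=\chi$ on $\Omega$. On $V(s)\smallsetminus\Omega$, every ideal containing $\cI^c$ has invariant $\prec\chi$.
\end{proposition}

\begin{proof}
Pass to a geometric germ over which the given point is rational. The nodal cover of $B$ is the cobordant blow-up of the nodal cover of $P$, followed by the base change $s=\tau\tau'$. Along a boundary component that misses the point, the nodal cover is smooth and has no effect on the invariant. The description above gives $\inv=\chi$ at the vertex, hence on $\Omega$ by Lemma~\ref{groupoid}. Lemma~\ref{jets} gives the second assertion.
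\end{proof}

\subsection{Semicontinuity}

\begin{lemma}\label{valuative}
Let $A$ be a complete discrete valuation ring. Let $\Spec A\to X$ send the closed point into $\varphi(W)$ and the generic point outside it. After a finite extension of $A$, it lifts to $B$ with $s\ne0$ and with closed point in $V(s)\smallsetminus\Omega$.
\end{lemma}

\begin{proof}
Consider lifts $a$ to $P$ over finite extensions of $A$, with the valuation extending that of $A$. We claim that $|a|$ attains a positive maximum. For sufficiently divisible $M$, the ideal $(u_i^{M/w_i})$ on $P\times_X\Spec A$ is nontrivial, but is trivial on the generic fiber. On its normalized blow-up, write its divisor as $\sum m_kC_k$ and the special fiber as $\sum n_kC_k$. Then $M|a|\le\max m_k/n_k$, with equality for a lift through a general point of a suitable $C_k$.

Take a maximal $a$, and choose $s$ with $\ord s=|a|/N$. This gives a point of $B$. Suppose that its reduction lies in $\Omega$. By smoothness, an arrow from the reduction to the vertex lifts over a finite extension of $A$. Its target is a lift $a'$ with $|a'|>N\ord s$, contrary to maximality.
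\end{proof}

\begin{proposition}\label{usc}
Every $x\in\varphi(W)$ has a neighborhood in which $\inv\prec\chi$ outside $\varphi(W)$. Hence $\inv$ is upper semicontinuous and takes finitely many values.
\end{proposition}

\begin{proof}
We use induction on $\chi$, over all stacks of dimension at most $\dim X$. This is allowed by Lemma~\ref{dimbound}.

Let $b\in V(s)\smallsetminus\Omega$. Its stabilizer in $[B/(R\rtimes\Gm)]$ relative to $X$ is an extension of a subgroup of $\Gm$ by a finite group. If that subgroup were $\Gm$, then finiteness of $R$ would give an arrow from $b$ to the vertex $\lim_{\lambda\to0}\lambda b$. This contradicts Proposition~\ref{drop}. So near $b$ the quotient has quasi-finite diagonal, and it is birational to an open substack of $X$.

By Proposition~\ref{drop} and induction, $\inv(\cI^c)\prec\chi$ on an open neighborhood $B^\circ$ of $V(s)\smallsetminus\Omega$. The image $X^\circ$ of $B^\circ\smallsetminus V(s)$ is open in $X$, and $\inv(\cI)\prec\chi$ there. By Lemma~\ref{valuative}, the constructible set $X^\circ\cup\varphi(W)$ contains every generization of $x$. It is therefore a neighborhood of $x$. Finiteness follows from noetherianity and well-ordering.
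\end{proof}

\subsection{The twisted weighted blow-up}

Let $C\subset V(\cI)$ be closed in $X$ and open in a level set $\{\inv=\chi\}$. By Proposition~\ref{usc}, $C=\bigcup\varphi_\alpha(W_\alpha)$ for finitely many presentations. Add an atlas $P_0$ of $X\smallsetminus C$, with $B_0=P_0\times\Gm$. Lemma~\ref{groupoid} gives a smooth groupoid $R$ on $B=\coprod B_\alpha$.

Let $B_+$ be obtained from $B$ by removing $\Omega$ and the points over $C$ with $s\ne0$. It is open and invariant, by Propositions~\ref{drop} and~\ref{usc}. The \emph{twisted weighted blow-up} of $C$ is
\[
X'=[B_+/(R\rtimes\Gm)]\longrightarrow X .
\]

\begin{theorem}\label{blowup}
The stack $X'$ is regular, and $X'\to X$ is proper with finite diagonal. It is an isomorphism outside $C$. The preimage of $C$ is the support of a regular divisor $D$, which forms an SNC divisor with the strict transform of $E$. Along $D$, every ideal containing $\cI^c$ has invariant $\prec\chi$. The construction is canonical and commutes with regular morphisms.
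\end{theorem}

\begin{proof}
By \eqref{product}, every point of a further $B_\alpha$ is equivalent to a point of the given ones. So the quotient is independent of the presentations. Presentations and $R$ commute with regular base change, which gives functoriality. The divisor $D$ is $V(s)$, and only properness and finiteness of the diagonal remain.

The diagonal is presented by the affine morphism $R|_{B_+}\times\Gm\to B_+\times_XB_+$. Let $(a,s)$ and $(a',s')$ be points of $B_+$ over a discrete valuation ring, with $ss'\ne0$ and with identified images in $X$. Suppose that $\ord s'>\ord s$. Then $(a',s)$ is a point of $B$ whose reduction lies on the vertex, hence outside $B_+$. Since $R$ is finite over $B\times_{X\times\bA^1}B$, this point is joined to $(a,s)$ by an arrow, a contradiction.

By symmetry $s'/s$ is a unit. After rescaling by it, finiteness of $R$ extends the generic arrow. So the diagonal is proper, hence finite. The existence part of the valuative criterion is Lemma~\ref{valuative}.
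\end{proof}

\section{Factorization of Normal Crossing Singularities}

\subsection{The invariant of an NC singularity}

By Popescu's theorem, the NC property can be checked on a geometric germ.

\begin{lemma}\label{nodalnc}
An ideal on $\sX$ is NC adapted to $E$ if and only if its pull-back to $\widetilde\sX$ is NC.
\end{lemma}

\begin{proof}
One direction is the substitution $e_i=\tau_i\tau_i'$. For the other, the parameters $y_i$ can be chosen in $\cI$. They are then independent modulo the $e_i$, and we restrict to $V(y)$. The pull-back is now generated by an invariant function $f$.

The divisible group $T$ preserves each branch of $f$, so each branch is defined by a semi-invariant parameter. Up to a unit, such a parameter is invariant or is one of $\tau_i,\tau_i'$. Since $f$ is invariant, $\tau_i$ and $\tau_i'$ occur with equal exponents.
\end{proof}

\begin{lemma}\label{ncinv}
Let $E=\emptyset$ and $\cI=(y_1,\dots,y_r,x_1^{a_1}\cdots x_m^{a_m})$, and put $d=\sum a_i$. The weights $1$ on $y$, $1/d$ on $x$ and $0$ on the other parameters define a stable center with $H=0$.
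\end{lemma}

\begin{proof}
An element of $G(U_{\ge\sigma})$ fixes the $y_i$. If the $x_i$ are present, it translates them and preserves their monomial. So it is the identity.
\end{proof}

\subsection{Proof of the Center Theorem~\ref{center}}

Pass to the nodal cover of a geometric germ at $x$, and lift $x'$ to the locus $\tau_i=\tau_i'$. By Lemma~\ref{nodalnc} we may assume that $X$ is a germ and $E=\emptyset$. The invariant $\chi$ is the one in Lemma~\ref{ncinv}.

\smallskip
\emph{The center is untwisted.} Run the construction at $x$. At level $1$ the group $G(V_1)$ is a linear space of translations, so it is trivial, and $\Theta=0$. By \eqref{newden}, the only other active level is $1/d$, where again $\Theta=0$. Thus $H=0$ and $P=X$.

The coordinates of weight $1$ may be chosen in $\cI$. This settles the case $d=1$. Otherwise, restrict to their zero locus. We now have $\cI\subset(x_1,\dots,x_m)^d$, and by stability no nonzero translation preserves the initial forms. Let $W=V(x_1,\dots,x_m)=\Spec A$. By Proposition~\ref{usc}, $x'\in W$. So at the generic point $\omega$ of $W$, the ideal $\cI$ defines an NC divisor of order $d$ with $m$ branches.

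\smallskip
\emph{The initial form splits.} Let $f$ be the greatest common divisor of $\cI$. It generates $\cI$ at $\omega$, so $\ord_xf\ge d=\ord_x\cI$. Hence $\cI=(f)$, and each irreducible factor of $f$ has the same order at $x$ as at $\omega$.

Let $g$ be the reduced equation of $V(f)$. Its initial form $g_m\in A[x_1,\dots,x_m]$ along $W$ is geometrically a product of $m$ linear forms at $\omega$, and therefore also at $x$. The initial form of $f$ at $x$ is a product of powers of the same linear forms. These are independent, since no translation preserves it.

The scheme of ordered factorizations of $g_m$ into linear forms, up to scalars, is finite over $A$. It is unramified because the factors are distinct. So it is a disjoint union of closed subschemes of $W$, one of which contains $\omega$. Thus $g_m$ splits over $A$, and we may assume that $g_m=\mu:=x_1\cdots x_m$.

\smallskip
\emph{The equation splits.} We use the reduced case of the factorization algorithm of \cite{W26}, which involves no division. Suppose that $g-\mu\in(x_1,\dots,x_m)^j$ with $j>m$, and let $g_j$ be its class in degree $j$. We claim that $g_j$ lies in the monomial ideal $(\mu/x_1,\dots,\mu/x_m)$. Since $A$ is a domain, this can be checked on a geometric germ at $\omega$.

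On that germ, $g=\varepsilon\prod(x_i+\phi_i)$ with $\varepsilon$ a unit and $\phi_i\in\fm^\nu$, for some $\nu\ge2$. If $\nu<j-m+1$, the part of degree $m-1+\nu$ of $\sum(\mu/x_i)\phi_i$ is divisible by $\mu$. Then $x_i$ divides the degree $\nu$ part of $\phi_i$, which can be absorbed into $\varepsilon$. So we may take $\nu=j-m+1$. Expanding the product gives
\[
g-\mu\in(\mu/x_1,\dots,\mu/x_m)+\fm^{j+1},
\]
which proves the claim.

Back on $X$, we can therefore remove $g_j$ by changing the $x_i$ by terms of degree $j-m+1$. In the limit $g=x_1\cdots x_m$, and $f$ is a monomial times a unit. So $\cI$ is NC at $x$. All its branches contain $W$, hence $x'$, so the types agree. \qed

\section{Proofs of the main desingularization theorems}

\subsection{Proof of the Principalization Theorem~\ref{thm:princ}}

Let $\chi$ be the maximum of $\inv$ on the closed set $X\smallsetminus X^\nc_*$, and let $C$ be the subset where it is attained. Then $C$ is closed by Proposition~\ref{usc}. It is open in $\{\inv=\chi\}$ by the Center Theorem. Blow it up by Theorem~\ref{blowup}, and pass to the controlled transform.

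Nothing changes outside $C$, and the invariant is $\prec\chi$ above $C$. Hence the maximum outside the allowed NC locus drops. The dimension does not increase, so the process terminates by Lemma~\ref{dimbound}. At that point every point of the stack is allowed.

Each step factors a power of the exceptional divisor out of the ideal, and earlier exceptional divisors pull back to sums of exceptional divisors. This gives (4). The invariant, the NC types and the blow-ups all commute with regular morphisms, which gives (5). \qed

\subsection{Proof of the Embedded Resolution Theorem~\ref{thm:emb}}

The ideal of the strict transform contains the controlled transform. By Theorem~\ref{blowup} its invariant also drops, and the same argument applies. \qed

\subsection{Proof of the Non-Embedded Resolution Theorem~\ref{thm:nonemb}}

We use the re-embedding argument of \cite{ATW24}. \'Etale-locally, embed $Y$ with positive codimension in a smooth $S$-scheme $X$. Apply Theorem~\ref{thm:emb} with $E=\emptyset$ and all types allowed.

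Two embeddings are compared through their product. So it suffices to consider a smooth morphism $X_1\to X$ compatible with the embeddings. \'Etale-locally along $Y$, we have $X_1=X\times\bA^k$ with ideal $\cI+(z_1,\dots,z_k)$.

If $P$ is a presentation for $\cI$, then $P\times\bA^k$, with $z$ of weight $1$, is one for the new ideal. Indeed, symmetries fix $z$, and no map of positive depth can involve $z$. Thus the invariant changes only by adding $k$ to $\chi(1)$, and the centers correspond. The spaces $B$ and $R$ are multiplied by $\bA^k$, and the strict transform is unchanged. Near the strict transform the situation is therefore reproduced after the blow-up.

By induction, $X_1\to X$ lifts to a neighborhood of the final strict transform and identifies the two strict transforms. The lift is unique up to a unique $2$-isomorphism, because its source is normal and its target has finite diagonal over $X$. So these identifications are compatible with composition, and the local resolutions and their exceptional divisors glue. The complement of the exceptional divisor is exactly $Y^\nc$. \qed

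\subsection{Proof of the Compactification Theorem~\ref{thm:comp}}

By Nagata's theorem, the scheme is a dense open subscheme of a proper $S$-scheme. Apply Theorem~\ref{thm:nonemb} to the latter. \qed

\section{Examples: wild pinch points}\label{sec:examples}

\subsection{An arithmetic pinch point}

The hypersurface $f=z^2+2y^2$ in $\bA^2_\ZZ$ is NC outside the point $(2,y,z)$. The construction assigns the weights $\frac12,\frac13,\frac13$ to $z,y,2$, and it adjoins a variable $\eta$ at level $\frac16$. With $w=z+\eta y$ and $x=2+\eta^2$ we have
\[
f=w^2+xy^2+(\eta^3-x\eta)wy .
\]
The weight of $\eta$ descends to $\frac1{18}$, where the construction ends. The cone is
\[
F=w^2+xy^2+\eta^3wy,\qquad\bar t(w,y,x,\eta;\delta)=(w+\delta y,\ y,\ x+\delta^2+\eta^3\delta,\ \eta).
\]
The set $\Omega$ is the $x'$-axis, and the controlled transform is
\[
w'^2+x'y'^2+(\eta'^3-s^4x'\eta')w'y' .
\]
This is NC on $B_+$, so one twisted blow-up suffices. At the double point on the exceptional divisor, the stabilizer is $\{\delta^2+\eta'^3\delta=0\}\cong\ZZ/2$. It exchanges the two branches and carries the wild monodromy of $\QQ(\sqrt{-2})$.

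\subsection{Wild stabilizers are necessary}

The argument of Abramovich and Temkin for $p=2$ \cite[\S2.3]{AT26} works for every $p$. Over $\overline{\mathbb F}_p$, consider the cover $\vartheta^p-\vartheta=c$ of the $c$-line. Let $Y\subset\PP^1\times\bA^p$ be the closure of
\[
\prod_{i\in\mathbb F_p}\big(x_0+(\vartheta+i)x_1+\dots+(\vartheta+i)^{p-1}x_{p-1}\big)=0 .
\]
It is NC over $\bA^1$. Let $Y'\to Y$ be any NC-preserving resolution by a stack, and let $C'$ be the normalized closure of $\bA^1\times\{0\}$ in $Y'$. The branches containing $C'$ form a finite \'etale cover of it, which extends the given cover of $\bA^1$.

If $Y'$ were tame, the inertia group at infinity would act through the component group of a linearly reductive stabilizer. That group has order prime to $p$, whereas the cover is wildly ramified. So in every characteristic $p$, Theorem~\ref{thm:nonemb} fails for tame stacks, and in particular for ordinary weighted blow-ups.

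\end{document}
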